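# The "Single Ring Theorem" in Total Variation and the Resolving Power of the Ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** The "Single Ring" theorem expresses the large $N$ eigenvalue density of a bi-unitarily invariant matrix $\phi$ through the Green's function of $\phi^\dagger\phi$ on the negative axis. We prove that, in the annular phase, the same function controls the joint distribution of all $N$ eigenvalues in total variation. For two singular spectra with equal determinants, the eigenvalue distributions merge if the logarithms of $\det(t+\phi^\dagger\phi)$ agree to within $N^{-\epsilon}$ for all $t\ge0$. They become mutually singular if these logarithms differ somewhere by more than $8\log N$. No regularity of the singular values is assumed. It follows that the whole spectrum depends only on the determinant and the first $c\log N$ moments of $\phi^\dagger\phi$, and we find the sharp constant $c$.

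## 1 Introduction

Many non-hermitean ensembles, such as $P(\phi)\propto e^{-N\,{\rm tr}V(\phi^\dagger\phi)}$, are invariant under left and right multiplication by unitary matrices. Given the eigenvalues $\sigma_1,\dots,\sigma_N$ of $\phi^\dagger\phi$, such a matrix has the form
$$\phi=W\Sigma^{1/2}U,\qquad \Sigma={\rm diag}(\sigma_i),\tag{1.1}$$
with $W,U$ independent Haar unitaries. Write $\langle f(\sigma)\rangle=N^{-1}\sum f(\sigma_i)$ and $F(w)=\langle (w-\sigma)^{-1}\rangle$. Feinberg and Zee [1] found that at large $N$ the eigenvalues of $\phi$ fill a disk or an annulus. The fraction $\gamma$ of them within radius $r$ solves
$$wF(w)=\gamma,\qquad w=\gamma r^2/(\gamma-1)\le0.\tag{1.2}$$
Feinberg, Scalettar and Zee [2] deduced the boundary formulas
$$R_{out}^2=\langle\sigma\rangle,\qquad R_{in}^{-2}=\langle\sigma^{-1}\rangle,\qquad \rho(R_{out})=\frac{2\langle\sigma\rangle}{\langle\sigma^2\rangle-\langle\sigma\rangle^2},\tag{1.3}$$
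where $\rho=2\,d\gamma/dr^2$. They also showed numerically that a gap among the $\sigma_i$ does not split the ring.

The limiting density was computed in free probability by Haagerup and Larsen [3], and convergence to it was proved in [4, 5]. Later work treated the support [6] and the fluctuations of analytic statistics [7]. Bao, Erdős and Schnelli [8] reached the optimal scale $N^{-1/2+\epsilon}$ in the bulk. At finite $N$, the mean density is known exactly [9], and Kieburg and Kösters [10] proved that the joint densities of eigenvalues and of singular values determine each other. Ensembles in which the theorem breaks down were studied in [11].

These asymptotic results concern linear statistics or the support. To our knowledge, none of them controls the joint distribution of all the eigenvalues. Here we determine when two singular spectra give asymptotically the same distribution.

Fix $0<a<b$ and $0<\delta<(b-a)^2/12$, and let
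$$\mathcal S_N=\{\sigma\in[a,b]^N:\ \langle\sigma^2\rangle-\langle\sigma\rangle^2\ge\delta\}.$$
Let $P_\sigma$ be the law of the unordered eigenvalues of (1.1), and let $\chi(t)=\prod_i(t+\sigma_i)$. Quantities belonging to a second spectrum $\tilde\sigma$ carry a tilde. Define
$$D=\sup_{t\ge0}\Big|\log\frac{\tilde\chi(t)}{\chi(t)}\Big|=N\sup_{w\le0}\Big|\int_{-\infty}^w(\tilde F-F)\Big|.\tag{1.4}$$

**Theorem.**

*(a) If $\sigma,\tilde\sigma\in\mathcal S_N$ and $\prod\sigma_i=\prod\tilde\sigma_i$, then for every $\epsilon>0$*
$$d_{TV}(P_\sigma,P_{\tilde\sigma})\le C(a,b,\delta,\epsilon)\,N^\epsilon\,(D+N^{-1})^{1/20}.$$

*(b) If $\sigma,\tilde\sigma\in[a,b]^N$ and $D>8\log N$, then $d_{TV}(P_\sigma,P_{\tilde\sigma})\ge1-C(a,b)N^{-2}$.*

The condition on the determinant is necessary, since $|\det\phi|$ is not random. It can always be met by dilating $\tilde\sigma$ by a factor $e^{O(D/N)}$, which at most doubles $D$.

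Part (a) covers every event at once: local correlations, extreme eigenvalues, smallest gaps, and any global feature. It extends to random singular values by averaging over a coupling. We do not treat the disk phase $a=0$ or real matrices. The exponent $1/20$ is not optimized, and the window $D=N^{o(1)}$ below $8\log N$ is left open.

The plan is as follows. Section 2 reduces the problem to the Cholesky pivots of $\phi^\dagger\phi$. Section 3 extends (1.3) to all intermediate radii and proves (b). Sections 4 and 5 prove (a), and also give an explicit approximation of $P_\sigma$ in total variation.

In Section 6 we draw the consequences. With
$$m_*=\frac{\log N}{\log\varrho},\qquad \varrho=\frac{\sqrt b+\sqrt a}{\sqrt b-\sqrt a},\tag{1.5}$$
the determinant and $(1+\epsilon)m_*$ moments $\langle\sigma^j\rangle$ fix $P_\sigma$ asymptotically, while $(1-\epsilon)m_*$ moments do not. Every spectrum can be imitated by one with $O(\log N)$ distinct singular values. The eigenvalues reveal the distribution of the $\sigma_i$ to a resolution of order $1/\log N$ and no better. The estimates on the unitary group are proved in the Appendix.

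## 2 The Method of Pivots and Invariant Ensembles

We write $A\lesssim B$ if $A\le C_\epsilon N^\epsilon B$ for every $\epsilon>0$. Constants may depend on $a,b,\delta$ and on fixed orders of differentiation. We use $|\cdot|_p$ for vector norms and $\|\cdot\|_p$ for Schatten norms. For a tensor, $\|\cdot\|_2^2$ is the sum of its squared entries. The $e_k$ are the coordinate vectors, $H=\{v:\sum v_k=0\}$, and $\Pi$ is the orthogonal projection onto $H$.

### 2.1 Eigenvalues and Pivots

Let $A=\phi^\dagger\phi=R^\dagger R$, with $R$ upper triangular with positive diagonal. Let $A_k$ be the upper left $k\times k$ block of $A$, and put
$$x_k=\log R_{kk}^2,\qquad d_k=x_1+\dots+x_k=\log\det A_k.$$
The following lemma is essentially contained in [10]. For Gaussian matrices it goes back to Kostlan [12].

**Lemma 1.** *Given $x$, let $z_k=e^{x_k/2+i\theta_k}$, with the angles drawn from the density proportional to $|\Delta(z)|^2=\prod_{k<l}|z_k-z_l|^2$. Then $\{z_k\}$ has law $P_\sigma$.*

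*Proof.* Suppose first that $\phi$ has a bi-unitarily invariant density $f$. Put $g(y)=\int f({\rm diag}\sqrt y+T)\,dT$, with $T$ strictly upper triangular.

By the Schur decomposition, the eigenvalues in random order have density proportional to $|\Delta(z)|^2g(|z_1|^2,\dots,|z_N|^2)$. In particular $g$ is symmetric. Integrating out the angles, the squared moduli have density proportional to ${\rm per}(y_k^{j-1})\,g(y)$.

By the QR decomposition, the $y_k=R_{kk}^2$ have density proportional to $\prod y_k^{N-k}\,g(y)$. Symmetrizing this gives the previous density, which proves the claim. The rule for choosing the angles is weakly continuous in $x$, so the case of fixed $\sigma$ follows by approximation. ∎

The rule does not involve $\sigma$. Hence $d_{TV}(P_\sigma,P_{\tilde\sigma})$ is at most the total variation distance between the laws of $x$ and $\tilde x$.

### 2.2 Exact Formulas

Let $\Lambda(s)=\log\mathbb E\,e^{s\cdot x}$ and $n_k=N-k$. For distinct $\sigma_i$, the Gelfand–Naimark formula (see [10]) reads
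$$e^{\Lambda(s)}=\frac{\Delta(n)}{\Delta(n+s)}\,\frac{\det(\sigma_i^{\,n_k+s_k})}{\det(\sigma_i^{\,n_k})}.\tag{2.1}$$
Thus, for all $\sigma$, $\Lambda$ is a symmetric function of $n+s$.

We need (2.1) when only one or two $s_k$ are nonzero. Related contour formulas appear in [13]. Write $\chi(t)=\sum_jc_jt^{N-j}$. Let $\xi_i>0$ be independent with $\mathbb P(\xi_i\le t)=t/(t+\sigma_i)$, and let $T_k$ be the $k$-th largest of them. Then
$$\mathbb P(T_k\le t)=\frac{\sum_{j<k}c_jt^{N-j}}{\chi(t)},\qquad \mathbb P(T_k>t)=\frac{\sum_{j\ge k}c_jt^{N-j}}{\chi(t)}.\tag{2.2}$$
The moments $M_k(u)=\mathbb E\,T_k^u$ are finite for $k-N-1<u<k$.

Consider polynomial interpolation at the nodes $\sigma_i$. The interpolant of $1/(z+t)$ is $[\chi(t)-\chi(-z)]/[(z+t)\chi(t)]$. Its coefficient of $z^{n_k}$ is $(-1)^{n_k}t^{-1-n_k}\,\mathbb P(T_k\le t)$. Now insert
$$z^\alpha=-\frac{\sin\pi\alpha}{\pi}\int_0^\infty \frac{t^\alpha\,dt}{z+t},\qquad -1<\alpha<0,$$
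and continue analytically in $\alpha$. We find that the coefficient of $z^{n_k}$ in the interpolant of $z^{n_k+u}$ is
$$h_k(u)=\frac{\sin\pi u}{\pi u}\,M_k(u).$$

By Cramer's rule, the ratio of determinants in (2.1) equals $h_k(u)$ at $s=ue_k$. At $s=ue_k+u'e_l$ it equals
$$h_k(u)h_l(u')-h_k(k-l+u')\,h_l(l-k+u).$$
The mixed derivative at zero of the logarithm of the Vandermonde prefactor is $-(k-l)^{-2}$. Hence
$$\Lambda(ue_k)-\log M_k(u)\quad\text{does not depend on }\sigma,\tag{2.3}$$
$${\rm Cov}(x_k,x_l)=\frac{M_k(k-l)\,M_l(l-k)-1}{(k-l)^2}\qquad(k\ne l).\tag{2.4}$$
Both statements extend to coinciding $\sigma_i$ by continuity.

### 2.3 Basic Estimates

Let $\mu=\mathbb Ex$ and $X=\sqrt N(x-\mu)$. Since $\sum x_k$ is constant, $X\in H$. Let $\mathcal C$ be the covariance of $X$, viewed as an operator on $H$, and let $Z$ be an independent centered Gaussian vector with covariance $\mathcal C$. For a function $G$ on $H$ put
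$$G_t(y)=\mathbb E\,G\big(e^{-t}y+\sqrt{1-e^{-2t}}\,Z\big).$$
The Appendix proves the following lemma. Parts (i) and (ii) do not use $\delta$.

**Lemma 2.** *Let $\sigma\in\mathcal S_N$.*

*(i) $\mathbb E\,e^{v\cdot(x-\mu)}\le e^{C|v|_2^2/N}$ for all $v\in\mathbb R^N$.*

*(ii) There are random $j$-linear forms $\Gamma_j$, with $\Gamma_1[v]=v\cdot x$, such that for smooth $G$*
$${\rm Cov}\big(\Gamma_j[v_1,\dots,v_j],G(x)\big)=\mathbb E\,\Gamma_{j+1}[v_1,\dots,v_j,\nabla G(x)].\tag{2.5}$$
*They satisfy the deterministic bound*
$$|\Gamma_j[v_1,\dots,v_j]|\lesssim N^{1-j}\,|v_1|_1|v_2|_\infty\cdots|v_j|_\infty.\tag{2.6}$$

*(iii) $\|\mathcal C^{-1}\|_\infty\lesssim1$.*

*(iv) If $G$ is continuous and $|G|\le1$, then $|\mathbb EG(X)-\mathbb EG_t(X)|\lesssim\sqrt t+N^{-1}$.*

Iterate (2.5) with $G=e^{s\cdot x}$. For fixed $J$ and real $s$ this gives
$$\Big|v\cdot\nabla\Lambda(s)-\sum_{j<J}\mathbb E\,\Gamma_j[v,s,\dots,s]\Big|\lesssim N^{1-J}|v|_1|s|_\infty^{J-1}.\tag{2.7}$$
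The cumulant tensors $K_j=\nabla^j\Lambda(0)$ therefore satisfy
$$K_j[v,s,\dots,s]=(j-1)!\,\mathbb E\,\Gamma_j[v,s,\dots,s].$$
By polarization, $K_j$ also obeys (2.6).

## 3 Boundaries and Intermediate Radii

Put $p_k=c_k/\binom Nk$ and $r_k^2=p_k/p_{k-1}$. Up to convention, these ratios form the finite S-transform of [14]. They contain (1.3), since
$$r_1^2=\langle\sigma\rangle,\qquad r_N^{-2}=\langle\sigma^{-1}\rangle,\qquad r_1^2-r_2^2=\frac{\langle\sigma^2\rangle-\langle\sigma\rangle^2}{(N-1)\langle\sigma\rangle}.$$
Order the eigenvalues of $\phi$ by decreasing modulus, and let $S_k=\sum_{i\le k}\log|\lambda_i|^2$.

**Lemma 3.** *For $\sigma\in[a,b]^N$, with probability at least $1-CN^{-2}$,*
$$|S_k-\log p_k|\le4\log N\quad\text{for all }k.\tag{3.1}$$

*Proof.* In the coupling of Lemma 1 we have $S_k\ge d_k$; compare [15]. All $k\times k$ principal minors of $A$ have the same law, so $\mathbb Ee^{d_k}=p_k$. Lemma 2(i) gives $\log p_k\le\mathbb Ed_k+C$ and $\mathbb Ee^{\mathbb Ed_k-d_k}\le C$. By Markov's inequality, $\mathbb P(S_k<\log p_k-4\log N)\le CN^{-4}$.

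For the upper bound we use Jensen's formula and Jensen's inequality:
$$e^{S_k}r^{2(N-k)}\le\prod_i\max(r^2,|\lambda_i|^2)\le\int_0^{2\pi}\frac{d\theta}{2\pi}\,|\det(re^{i\theta}-\phi)|^2.$$
By Schur orthogonality, the right side has mean $\sum_jr^{2(N-j)}p_j$, as in [16]. By Newton's inequalities $r_j$ is nonincreasing in $j$, so for $r=r_k$ the term $j=k$ is the largest. Hence $\mathbb Ee^{S_k}\le(N+1)p_k$. Markov's inequality and a union bound finish the proof. ∎

The coefficients $c_k$ are positive. So if $D>8\log N$, then $|\log(\tilde p_k/p_k)|>8\log N$ for some $k$. The events (3.1) for $\sigma$ and $\tilde\sigma$ are then disjoint. This proves part (b).

## 4 Cumulants of the Pivots

We turn to part (a), and put $\eta=D+N^{-1}$. We may assume that $N$ is large and $\eta\le N^{-\epsilon}$, since otherwise the claim is trivial.

### 4.1 The Coefficients

We first show that
$$|\tilde c_j/c_j-1|\lesssim\eta\quad\text{for all }j.\tag{4.1}$$
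The cases $j=0,N$ are trivial.

The function $f=\log(\tilde\chi/\chi)$ is analytic on the Riemann sphere outside $[-b,-a]$. It is $O(N)$ on a fixed neighborhood of $[0,\infty]$, and $|f|\le\eta$ on $[0,\infty]$. By the two-constants theorem,
$$|f|\le\eta^{1-o(1)}(CN)^{o(1)}\lesssim\eta$$
at all points within chordal distance $N^{-1/3}$ of $[0,\infty]$.

Let $B=\#\{i:\xi_i>t\}$, so that $\mathbb P(B=j)=c_jt^{N-j}/\chi(t)$. Choose $t$ so that $\mathbb EB=j$. Then
$$v={\rm Var}\,B\asymp\frac{Nt}{(1+t)^2}\asymp\frac{j(N-j)}N.$$
For a sum of independent Bernoulli variables, an integer mean is a mode [17]. Chebyshev's inequality therefore gives $\mathbb P(B=j)\ge c/\sqrt v$.

Next, $|\chi(te^{i\theta})|\le\chi(t)e^{-cv\theta^2}$ for $|\theta|\le\pi$, and likewise for $\tilde\chi$. Cauchy's formula gives
$$\Big|\frac{\tilde c_j}{c_j}-1\Big|\,\mathbb P(B=j)\le\int_{-\pi}^\pi\frac{|\tilde\chi(te^{i\theta})-\chi(te^{i\theta})|}{\chi(t)}\,\frac{d\theta}{2\pi}.$$
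The range $|\theta|>\log N/\sqrt v$ contributes $O(e^{-c\log^2N})$. On the remaining range, $te^{i\theta}$ lies within chordal distance $C\log N/\sqrt N$ of $t$, so the contribution is $\lesssim\eta/\sqrt v$. This proves (4.1).

Both expressions in (2.2) are ratios of sums of positive terms. Integrating the first against $t^{u-1}$ for $u<0$, and the second for $u>0$, we obtain
$$|\tilde M_k(u)/M_k(u)-1|\lesssim\eta\qquad\text{uniformly in }k-N-1<u<k.\tag{4.2}$$

### 4.2 The Diagonal Cumulants

Fix a small $\epsilon'>0$. By (2.3) and (4.2), $|\tilde\Lambda(ue_k)-\Lambda(ue_k)|\lesssim\eta$ on at least one of the intervals $\pm[0,N^{1-\epsilon'}]$.

By (2.7) with $J>2/\epsilon'$, each of the two functions differs there from its Taylor polynomial of degree $J-1$ by $\lesssim N^{-1}$. All norms on polynomials of fixed degree are equivalent, and $\epsilon'$ is arbitrary. Hence
$$|\tilde K_j(k,\dots,k)-K_j(k,\dots,k)|\lesssim\eta N^{-j},\qquad j=1,2,3.\tag{4.3}$$

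### 4.3 The Off-Diagonal Cumulants

The permutation symmetry of (2.1) makes the remaining entries small.

**Lemma 4.** *For $j=2,3$ and $l\notin\{k_1,\dots,k_{j-1}\}$, we have $|K_j(k_1,\dots,k_{j-1},l)|\lesssim N^{-j}$.*

*Proof.* Call this entry $g(l)$, and let $I$ be the set of allowed $l$. By (2.6), $\sum_l|g(l)|\lesssim N^{1-j}$, so $\min_I|g|\lesssim N^{-j}$. It suffices to bound the total variation of $g$ along $I$.

Let $l<l'$ be consecutive in $I$, so that $l'-l\le3$. Put $w_l=e_l-e_{l'}$ and
$$\Phi(u)=\partial_{k_1}\cdots\partial_{k_{j-1}}\Lambda(uw_l).$$
The shift by $(l-l')w_l$ exchanges $n_l$ and $n_{l'}$. Therefore $\Phi(l-l')=\Phi(0)$.

Now expand $\Phi$ at zero. We have $\Phi'(0)=g(l)-g(l')$, and (2.6) gives $|\Phi^{(i)}(0)|\lesssim N^{-j-1}$ for each fixed $i\ge3$. For $|u|\le3$, $\Phi^{(j+3)}(u)$ is a cumulant of order $2j+2$ under a boundedly reweighted measure. It is $O(N^{-j-1})$ by Lemma 2(i). Hence
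$$|g(l)-g(l')|\lesssim|K_{j+1}[e_{k_1},\dots,e_{k_{j-1}},w_l,w_l]|+N^{-j-1}.$$

Split the $w_l$ into two families, each consisting of vectors with disjoint supports. Within one family, for any signs $s_l$ and independent random signs $\varepsilon_l$,
$$\sum_ls_lK_{j+1}[\dots,w_l,w_l]=\mathbb E_\varepsilon K_{j+1}\Big[\dots,\sum_l\varepsilon_ls_lw_l,\sum_l\varepsilon_lw_l\Big]\lesssim N^{-j},$$
again by (2.6). So the total variation is $\lesssim N^{-j}$. ∎

Combining Lemma 4 with (2.4) and (4.2), we get for $k\ne l$
$$|\tilde K_2(k,l)-K_2(k,l)|\lesssim\min\big(N^{-2},\ \eta\,(k-l)^{-2}\big).$$
The sum of the squares of these bounds is $\lesssim\eta^{1/2}N^{-2}$.

For the third cumulant, Khintchine's inequality and (2.6) give
$$\sum_{l,m}|K_3(k,l,m)|\le C\sqrt N\sum_l\mathbb E_\varepsilon|K_3[e_k,e_l,\varepsilon]|\lesssim N^{-3/2}.$$
By Lemma 4, the entries not of the form $(k,k,k)$ are $\lesssim N^{-3}$. Their squares therefore sum to $\lesssim N^{-7/2}$.

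Let $\kappa_k=\mathbb EX_k^3$, so that $|\kappa_k|\lesssim N^{-1/2}$, and let $\kappa$ denote the diagonal 3-tensor with these entries. Together with (4.3), we have shown
$$\sqrt N|\tilde\mu-\mu|_2\lesssim\eta,\qquad \|\tilde{\mathcal C}-\mathcal C\|_2\lesssim\eta^{1/4},\qquad \|N^{3/2}\tilde K_3-\kappa\|_2\lesssim\eta^{1/4}.\tag{4.4}$$
The last bound also holds without the tilde. Finally, inserting independent random signs in the last three slots of (2.6) gives
$$\|N^2\Gamma_4\|_2\lesssim N^{-1/2}.\tag{4.5}$$

## 5 From Three Cumulants to the Joint Distribution

Let $G$ be continuous on $H$ with $|G|\le1$, and extend it to $\mathbb R^N$ through $\Pi$. Put
$$t=\eta^{1/10},\qquad h=N^{-1/4},\qquad \beta=\|\mathcal C^{-1}\|_\infty\lesssim1.$$
Gaussian integration by parts and Bessel's inequality for Hermite polynomials give
$$\|\nabla^jG_t\|_2\le\sqrt{j!}\,(\beta/t)^{j/2}.\tag{5.1}$$

### 5.1 A Common Reference Distribution

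Let $h_k={\rm sgn}(\kappa_k)\,h$. For $0\le\theta\le1$, let $Y_\theta$ be independent of $X$ and $\tilde X$, and equal to the sum of the following independent terms:

- a centered Gaussian vector with covariance $(1-\theta)\,\mathcal C-(1-\theta^{3/2})\,\Pi\,{\rm diag}(|\kappa_k|/h)\,\Pi$;
- for each $k$, the vector $h_k\Pi e_k$ times a centered Poisson variable with parameter $(1-\theta^{3/2})|\kappa_k|/h^3$.

The covariance is nonnegative, because $|\kappa_k|/h\lesssim N^{-1/4}$ and $1-\theta^{3/2}\le\frac32(1-\theta)$. Note that $Y_1=0$.

We differentiate $\mathbb EG_t(\sqrt\theta\tilde X+Y_\theta)$ in $\theta$. In the term containing $\tilde X\cdot\nabla G_t$ we apply (2.5) three times. The Poisson increments are expanded in Taylor series, which converge by (5.1). The derivative is the expectation of
$$\tfrac12(\tilde{\mathcal C}-\mathcal C):\nabla^2G_t+\tfrac{\sqrt\theta}4\,(N^{3/2}\tilde K_3-\kappa):\nabla^3G_t+\tfrac\theta2\,N^2\tilde\Gamma_4:\nabla^4G_t-\tfrac{3\sqrt\theta}2\sum_{j\ge4}\sum_k\frac{\kappa_kh_k^{\,j-3}}{j!}\,\partial_k^jG_t,$$
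where a colon denotes full contraction.

We have $|\kappa|_2\lesssim1$ and $h^2\beta/t\to0$. So by (5.1) the last series is $\lesssim ht^{-2}$. The other terms are bounded by (4.4), (4.5) and (5.1). The same computation applies to $X$, and we obtain
$$|\mathbb EG_t(\tilde X)-\mathbb EG_t(Y_0)|+|\mathbb EG_t(X)-\mathbb EG_t(Y_0)|\lesssim\eta^{1/4}t^{-2}.\tag{5.2}$$

### 5.2 Removing the Noise

Since the determinants agree, $\nu=\sqrt N(\tilde\mu-\mu)$ lies in $H$. We must compare $\mathbb EG(X)$ with $\mathbb EG(\tilde X+\nu)$.

By Lemma 2(iv), up to errors $\lesssim\sqrt t$, these equal respectively
$$\mathbb EG_t(X)\qquad\text{and}\qquad\mathbb E\,G\big(e^{-t}\tilde X+\nu+\sqrt{1-e^{-2t}}\,\tilde Z\big).$$
In the second expression, replace the Gaussian vector $\nu+\sqrt{1-e^{-2t}}\,\tilde Z$ by $\sqrt{1-e^{-2t}}\,Z$. By Pinsker's inequality and Lemma 2(iii), this costs $\lesssim|\nu|_2/\sqrt t+\|\tilde{\mathcal C}-\mathcal C\|_2$. The result is $\mathbb EG_t(\tilde X)$.

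Now (4.4) and (5.2) give
$$|\mathbb EG(X)-\mathbb EG(\tilde X+\nu)|\lesssim\sqrt t+\eta^{1/4}t^{-2}=2\eta^{1/20}.$$
Taking the supremum over $G$ and applying Lemma 1 proves part (a). ∎

The case $\tilde\sigma=\sigma$ gives a further result. With $t=N^{-1/10}$, the vector $x$ is within total variation distance $\lesssim N^{-1/20}$ of
$$\mu+N^{-1/2}\big(e^{-t}Y_0+\sqrt{1-e^{-2t}}\,Z\big).$$
This is a Gaussian vector plus independent Poisson terms, and all its parameters are determined by (2.3) and (2.4). Through Lemma 1 it gives an explicit approximation of the full law $P_\sigma$.

## 6 Moments and Multi-Cut Spectra

Say that $\sigma$ and $\tilde\sigma$ are *$m$-matched* if they have the same product and $\langle\sigma^j\rangle=\langle\tilde\sigma^j\rangle$ for all $j\le m$. Recall $m_*$ from (1.5), and fix $0<\epsilon<1$.

### 6.1 The Number of Visible Moments

**Corollary 1.** *If $m\ge(1+\epsilon)m_*$, then $d_{TV}(P_\sigma,P_{\tilde\sigma})\lesssim N^{-\epsilon/20}$ for all $m$-matched pairs in $\mathcal S_N$. If $m\le(1-\epsilon)m_*$, there are $m$-matched pairs in $\mathcal S_N$ with $d_{TV}(P_\sigma,P_{\tilde\sigma})\to1$.*

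*Proof.* Write $\sigma=\frac{a+b}2+\frac{b-a}2\cos\alpha$. For $t\ge0$, define $\zeta>1$ by $\zeta+\zeta^{-1}=2(2t+a+b)/(b-a)$. Then $\zeta\ge\varrho$, and
$$\log(t+\sigma)={\rm const}(t)-2\sum_{j\ge1}\frac{\cos j\alpha}{j\,(-\zeta)^j}.$$
The terms with $j\le m$ are polynomials of degree at most $m$ in $\sigma$. Hence $D\le CN\varrho^{-m}$, and part (a) applies.

For the converse, take $n=\lfloor(1-\epsilon)m_*\rfloor+2$. With $\mathsf T_n$ the Chebyshev polynomial, put
$$q_\pm(z)=\mathsf T_n\Big(\frac{2z-a-b}{b-a}\Big)\pm\frac z{2b}.$$
Each $q_\pm$ alternates in sign at the $n+1$ extrema of the Chebyshev term, so it has $n$ roots in $[a,b]$.

Form $\sigma$ and $\tilde\sigma$ from $\lfloor N/n\rfloor$ copies of the roots of $q_+$ and $q_-$ respectively, and pad both with the value $a$. The polynomials differ only in the coefficient of $z$, so the spectra are $(n-2)$-matched. Their variance tends to $(b-a)^2/8>\delta$.

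At $z=-1/n$ the Chebyshev term has size $\asymp\varrho^n$. Evaluating (1.4) at $t=1/n$ therefore gives
$$D\ge cNn^{-2}\varrho^{-n}\ge cN^\epsilon/\log^2N,$$
and part (b) applies. ∎

### 6.2 Spectra with Few Distinct Singular Values

**Corollary 2.** *For every $\sigma\in\mathcal S_N$ there is $\tilde\sigma\in\mathcal S_N$ with at most $(1+\epsilon)m_*+4$ distinct entries such that $d_{TV}(P_\sigma,P_{\tilde\sigma})\lesssim N^{-\epsilon/20}$.*

*Proof.* We use the argument behind the degree principle for symmetric polynomials [18]. Let $m=\lceil(1+\epsilon)m_*\rceil$. Maximize $\langle\tilde\sigma^{m+1}\rangle$ over the compact set of $\tilde\sigma\in[a,b]^N$ that are $m$-matched with $\sigma$.

Suppose that a maximizer had $m+2$ distinct entries in $(a,b)$. In those variables, the Jacobian of $(\langle\log\tilde\sigma\rangle,\langle\tilde\sigma\rangle,\dots,\langle\tilde\sigma^{m+1}\rangle)$ is a nonzero multiple of a Vandermonde determinant. The last moment could then be increased with the others held fixed, which is a contradiction.

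So a maximizer has at most $m+3$ distinct entries, and Corollary 1 applies. ∎

Thus a single band of singular values and a suitable set of $O(\log N)$ isolated points produce eigenvalues that no test can tell apart. This goes well beyond the two-cut example of [2], where only the shape of the support was compared.

### 6.3 The Resolution of the Ring

Let $W_1$ be the Wasserstein distance between the empirical distributions of two spectra.

**Corollary 3.** *With the infimum taken over all estimators $\hat\sigma$ based on the eigenvalues of $\phi$,*
$$\inf_{\hat\sigma}\ \sup_{\sigma\in[a,b]^N}\mathbb E\,W_1(\hat\sigma,\sigma)\asymp\frac1{\log N}.$$

*Proof.* For the lower bound, let $\sigma$ be equally spaced in $[a,b]$ and take $\tilde\sigma$ from Corollary 2. Since $\tilde\sigma$ has $O(\log N)$ distinct values, $W_1(\sigma,\tilde\sigma)\ge c/\log N$. The two eigenvalue laws merge in total variation, so the risk of any estimator is at least $c'/\log N$ for one of the two spectra.

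For the upper bound, choose any $\hat\sigma\in[a,b]^N$ that satisfies (3.1) for the observed eigenvalues, if there is one. By Lemma 3, the distance (1.4) between $\sigma$ and $\hat\sigma$ is at most $8\log N$ with probability $1-O(N^{-2})$.

The two-constants theorem then bounds $N^{-1}\log(\hat\chi/\chi)$ by $CN^{-c}$ on the circle $|t|=2b$. By Cauchy's estimates, the $j$-th moments of the two spectra differ by at most $C^jN^{-c}$.

We finish with the moment argument of [19]. By Jackson's theorem, a 1-Lipschitz function vanishing at $a$ is within $C/m$ on $[a,b]$ of a polynomial of degree $m$, whose coefficients are at most $C^m$. So $W_1\le C/m+C^mN^{-c}$. Take $m$ to be a small multiple of $\log N$. ∎

## Appendix A: Calculus on the Unitary Group

Here we prove Lemma 2. The use of iterated gradients and Stein kernels follows [20, 21].

We may take $U$ to be Haar distributed on $SU(N)$, with the Hilbert–Schmidt metric and Laplacian $L$. The Ricci curvature is $N/2$ and the diameter is $O(\sqrt N)$. The Bakry–Émery theory [22] gives
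$$|\nabla e^{uL}f|\le e^{-Nu/2}\sup|\nabla f|,\qquad{\rm Var}f\le\frac2N\mathbb E|\nabla f|^2,\qquad\mathbb Ee^{f-\mathbb Ef}\le e^{\sup|\nabla f|^2/N}.\tag{A.1}$$
For $Y\in su(N)$, let $\partial_Y$ be the derivative along $Ue^{sY}$. It commutes with $L$.

### A.1 Derivative Bounds

Let $\mathcal T$ keep the strictly upper triangular part of a matrix and half of its diagonal. Differentiating $A=R^\dagger R$, with $\partial_YA=[A,Y]$, gives
$$\partial_YR=\mathcal T\big(RYR^{-1}-(R^\dagger)^{-1}YR^\dagger\big)R,\qquad \nabla(v\cdot x)=\mathcal G_v:=R^\dagger v(R^\dagger)^{-1}-R^{-1}vR.\tag{A.2}$$
Here $v$ is viewed as a diagonal matrix. Since $\|\mathcal G_v\|_p\le2\sqrt{b/a}\,|v|_p$, part (i) follows from (A.1).

The map $\mathcal T$ is an integral of conjugations by diagonal unitaries against a Dirichlet-type kernel. Its norm on every Schatten class is therefore $O(\log N)$. Repeated use of (A.2) and Hölder's inequality gives
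$$\|\partial_{Y_1}\cdots\partial_{Y_i}\mathcal G_v\|_r\lesssim|v|_p\prod_\alpha\|Y_\alpha\|_{q_\alpha},\qquad\frac1r=\frac1p+\sum_\alpha\frac1{q_\alpha}\le1.\tag{A.3}$$

Call a multilinear family of functions $f[v_1,\dots,v_j]$ *tame* if, for each fixed $i\ge0$,
$$|\partial_{Y_1}\cdots\partial_{Y_i}f|\lesssim\prod_\gamma|v_\gamma|_{p_\gamma}\prod_\alpha\|Y_\alpha\|_{q_\alpha}\quad\text{whenever}\quad\sum_\gamma\frac1{p_\gamma}+\sum_\alpha\frac1{q_\alpha}=1.\tag{A.4}$$
By (A.3), $v\cdot x$ is tame.

Let $f$ be tame, and put $\psi=(-L)^{-1}(f-\mathbb Ef)$. For $i\ge1$, the function $g=\partial_{Y_1}\cdots\partial_{Y_i}f$ has mean zero. Let $B$ be the right side of (A.4). Then $|g|\lesssim B$, and one more derivative with $q=\infty$ gives $|\nabla g|\lesssim B$. By (A.1),
$$|e^{uL}g|\lesssim B\min(1,\sqrt Ne^{-Nu/2}).$$
Integrating over $u$, we find
$$|\partial_{Y_1}\cdots\partial_{Y_i}\psi|\lesssim B/N.\tag{A.5}$$
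By (A.3), (A.5) and the Leibniz rule, the family $N\langle\nabla\psi,\mathcal G_v\rangle$ is tame, with $v$ as an extra argument.

Now define
$$\Gamma_{j+1}[v_1,\dots,v_j,v]=\big\langle\nabla(-L)^{-1}(\Gamma_j-\mathbb E\Gamma_j)[v_1,\dots,v_j],\ \mathcal G_v\big\rangle.$$
By induction $N^{j-1}\Gamma_j$ is tame, which contains (2.6). Integration by parts gives (2.5). This proves part (ii).

### A.2 A Lower Bound on the Covariance

For $u\in H$, let $f_u=\sum u_kA_{kk}$ and $\bar u_l=u_1+\dots+u_l$. We have $LA=-2N(A-\langle\sigma\rangle)$. Hence, for smooth $f$,
$${\rm Cov}(f,f_u)=\frac1{2N}\mathbb E\langle\nabla f,\nabla f_u\rangle,\qquad\|\nabla f_u\|_p\le2b|u|_p.\tag{A.6}$$

The variable $d_l$ is invariant under permutations of the first $l$ coordinates, and of the last $N-l$. Since ${\rm tr}A$ is constant, it follows that for $1\le l<N$
$${\rm Cov}(d_l,f_u)=\frac{\alpha_l\bar u_l}N,\qquad\alpha_l=\frac{N^2\,{\rm Cov}(d_l,{\rm tr}A_l)}{l(N-l)}.$$
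Let $B_l$ be the upper right $l\times(N-l)$ block of $A$. Then (A.2) and (A.6) give
$${\rm Cov}(d_l,{\rm tr}A_l)=N^{-1}\,\mathbb E\,{\rm tr}(B_l^\dagger A_l^{-1}B_l).$$
An off-diagonal entry of $A$ has mean square $N(\langle\sigma^2\rangle-\langle\sigma\rangle^2)/(N^2-1)$. Therefore $\delta/b\le\alpha_l\le C$.

Since $\|\mathcal G_{e_l}\|_1\le C$, (A.6) also gives $|{\rm Cov}(x_l,f_u)|\le C|u|_\infty/N$. For $2\le l<N$, choose $u$ with $|u|_\infty\le1$ and $\bar u_{l-1}=\bar u_l=\min(l-1,N-l)$. This yields
$$|\alpha_l-\alpha_{l-1}|\le C/\min(l-1,N-l).\tag{A.7}$$

Given $v\in H$, define $u\in H$ by $\bar u_l=\bar v_l/\alpha_l$ for $l<N$. Using (A.7) and $\bar v_l^2\le\min(l,N-l)|v|_2^2$, we get $|u|_2\lesssim|v|_2$. Summation by parts gives
$${\rm Cov}(v\cdot x,f_u)=\frac1N\sum_{l<N}(v_l-v_{l+1})\bar v_l=\frac{|v|_2^2}N.$$
By (A.1), ${\rm Var}f_u\lesssim|v|_2^2/N$. The Cauchy–Schwarz inequality now gives ${\rm Var}(v\cdot x)\gtrsim|v|_2^2/N$. This proves part (iii).

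### A.3 Stability under Gaussian Noise

Let $V_k=\nabla(-L)^{-1}X_k$, regarded as a vector field, and let $\tau_{kl}=V_kX_l=N\Gamma_2[e_k,e_l]$. The matrix $\tau$ is tame, acts on $H$, and has mean $\mathcal C$. We claim that for each fixed odd $q$,
$$\mathbb E\|\tau-\mathcal C\|_{2q}^{2q}\lesssim N^{1-q}.\tag{A.8}$$

This is a matrix Poincaré inequality, in the spirit of [23]. Let $M$ be the symmetric $2N\times2N$ dilation of $\tau(U)-\tau(U')$, with $U'$ an independent copy of $U$. Let $\partial_\alpha$ run over an orthonormal frame of $SU(N)^2$.

Tameness with exponents $(2,\infty,2)$ and a random sign vector $\varepsilon$ give
$$\sum_{\alpha,l}(\partial_\alpha\tau[v,e_l])^2=\mathbb E_\varepsilon|\nabla\tau[v,\varepsilon]|^2\lesssim|v|_2^2.$$
The same holds for the transpose. Thus $\|\sum_\alpha(\partial_\alpha M)^2\|_\infty\lesssim1$.

Exchanging $U$ and $U'$ shows that $\mathbb EM^q=0$. Diagonalizing $M$ shows that $\|\partial_\alpha M^q\|_2^2\le q^2\,{\rm tr}\,M^{2q-2}(\partial_\alpha M)^2$. The Poincaré inequality, applied to each entry of $M^q$, gives
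$$\mathbb E\,{\rm tr}M^{2q}\lesssim N^{-1}\,\mathbb E\,{\rm tr}M^{2q-2}\le N^{-1}(2N)^{1/q}\,(\mathbb E\,{\rm tr}M^{2q})^{1-1/q}.$$
Jensen's inequality now yields (A.8).

Let $\omega\in[0,1]$ be a fixed smooth cutoff function of $(2\beta\|\tau-\mathcal C\|_{2q})^{2q}$, where $\beta=\|\mathcal C^{-1}\|_\infty$. We take it equal to one below $1/2$ and to zero above $1$. Then $\mathbb P(\omega\ne1)\lesssim N^{1-q}$. On the support of $\omega$, the inverse $\vartheta=\tau^{-1}$ on $H$ has norm $\lesssim1$.

The divergence of $V_k$ is $-X_k$, and $\partial_mf(X)=\sum_k\vartheta_{mk}V_k(f(X))$ for a function $f$ on $H$. Integrating by parts, we obtain for smooth $g$
$$\mathbb E\big[\omega\,(\mathcal C:\nabla^2g-X\cdot\nabla g)(X)\big]=\mathbb E[S\cdot\nabla g(X)],\tag{A.9}$$
where
$$S=-\omega(\tau-\mathcal C)\vartheta X-\mathcal C\vartheta\,(V_k\omega)_k+\omega\,\mathcal C\vartheta\sum_k(V_k\tau)\vartheta e_k.$$

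We bound the three terms in turn, noting that $\|\mathcal C\|_\infty\le C$ by part (i).

1. By (A.8) and $\mathbb E|X|_2^2\le CN$, the first term has mean length $\lesssim N^{1/(2q)}$.
2. The second term vanishes unless $\omega\ne1$, and is bounded by a power of $N$ that does not depend on $q$. Its mean length is $O(1)$ for large $q$.
3. For the third term, (A.5) gives $\|\sum y_kV_k\|_\infty\lesssim N^{-1/2}|y|_\infty$. Averaging over a standard Gaussian vector $y$ and using tameness,
$$\Big|\sum_{k,l}(V_k\tau_{ml})\vartheta_{lk}\Big|=\Big|\mathbb E_y\sum_ky_kV_k\tau[e_m,w]\big|_{w=\vartheta y}\Big|\lesssim N^{-1/2}\,\mathbb E_y\big(|y|_\infty|\vartheta y|_\infty\big)\lesssim N^{-1/2}.$$
This holds for each $m$, so the third term has length $\lesssim1$.

Thus $\mathbb E|S|_2\lesssim N^{1/(2q)}$.

The operator on the left of (A.9) generates the semigroup $G\mapsto G_u$. Also $|\nabla G_u|_2\le(\beta/u)^{1/2}$, by Gaussian integration by parts. Apply (A.9) to $g=G_u$ and integrate over $0<u<t$:
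$$|\mathbb EG(X)-\mathbb EG_t(X)|\lesssim N^{1/(2q)}\sqrt t+N^{1-q}.$$
Since $q$ is arbitrarily large, part (iv) follows. ∎
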